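\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nm}[1]{\Vert #1\Vert}

\title{Local spectral expansion approach to shuffling linear extensions:\\ Sharp spectral gap and optimal mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove both conjectures of Ayyer, Schilling and Thi\'ery on the random-to-random shuffle of the linear extensions of an $n$-element poset. The second eigenvalue is at most $(1+\frac1n)(1-\frac2n)$, with equality exactly for disconnected posets, and the mixing time is $O(n\log n)$. The eigenvalue bound comes from an operator form of the descent of spectral gaps through links. The mixing bound gives a sampler for linear extensions that runs in time $O(n^2\log n)$, improving on $O(n^3\log n)$.
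\end{abstract}

\section{Introduction}

Let $(P,\prec)$ be a poset with $n\geq 2$ elements. A linear extension of $P$ is a listing $\pi=(\pi_1,\dots,\pi_n)$ of its elements in which $u$ comes before $v$ whenever $u\prec v$. Denote the set of linear extensions by $L$. For $1\leq j\leq n-1$, the toggle $\tau_j$ acts on $L$ from the right by
$$\pi\tau_j=\begin{cases}
(\pi_1,\dots,\pi_{j+1},\pi_j,\dots,\pi_n) & \pi_j,\pi_{j+1}\text{ are incomparable,}\\
\pi & \text{otherwise.}
\end{cases}$$
The \emph{random-to-random shuffle} is the Markov chain on $L$ that picks $i,j\in\{1,\dots,n\}$ independently and uniformly, and moves from $\pi$ to
$$\begin{cases}
\pi\tau_i\tau_{i+1}\cdots\tau_{j-1} & i<j,\\
\pi & i=j,\\
\pi\tau_{i-1}\tau_{i-2}\cdots\tau_{j} & i>j.
\end{cases}$$
Its transition matrix $M$ is symmetric, and we denote the second largest eigenvalue of $M$ by $\lambda_2(P)$. Fixing $j=n$ gives the uniform \emph{promotion chain} of \cite{AKS}.

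\begin{remark}
If $P$ is an antichain, the shuffle removes a random card from a deck and reinserts it at a random place. In that case the spectrum was found by Dieker and Saliola \cite{DS}, and the mixing time is $(\frac34+o(1))n\log n$ \cite{BN}. These results use the representation theory of the symmetric group. For a general poset the toggles do not satisfy the braid relations.
\end{remark}

Sampling from $L$ is a classical problem, and computing $|L|$ is $\#P$-complete \cite{BW}. The standard samplers apply one toggle at a time, following Karzanov and Khachiyan \cite{KK}. Bubley and Dyer \cite{BD} obtained the running time $O(n^3\log n)$. Wilson \cite{Wil} showed that this is the exact worst-case order for the chain of \cite{KK}, and Huber \cite{Hub} matched it with a perfect sampler. To our knowledge no better bound was known for general posets. Ayyer, Schilling and Thi\'ery \cite{AST} introduced the shuffle above and made two conjectures:
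\begin{itemize}
\item $\lambda_2(P)\leq(1+\frac1n)(1-\frac2n)$, with equality when $P$ is disconnected.
\item The mixing time of the shuffle is $O(n\log n)$.
\end{itemize}

We approach the first conjecture through Oppenheim's descent of spectral gaps \cite{Opp}, which builds on Garland's method \cite{Gar} (see \cite{CL} for a recent account). There, an eigenfunction is restricted to the links of a simplicial complex, and the gaps of the links force a quadratic inequality on its eigenvalue. Connectivity rules out the trivial root, so a gap $\lambda$ in the links gives a gap $2-\frac1\lambda$ one level down.

Linear extensions are the top simplices of a complex whose $1$-dimensional links have gap at least $\frac12$. This is too small for the theorem of \cite{Opp}. Leake, Lindberg and Oveis Gharan \cite{LLO} proved a descent theorem at this threshold for path complexes, and applied it to the single-toggle chain. A step of the shuffle is a long word in the toggles, so we need a different form of descent. We state its hypothesis in terms of operators.

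\begin{definition}
\label{def:system}
A \emph{path system} is a finite dimensional real inner product space $H$ with self-adjoint involutions $\tau_1,\dots,\tau_{n-1}$ such that $\tau_i\tau_j=\tau_j\tau_i$ whenever $|i-j|\geq2$. It has \emph{$\frac12$-local spectral expansion} if for every $1\leq j\leq n-2$ and every $x\in H$ with $\tau_jx=x$,
\begin{equation}
\label{eq:link}
\ip{\tau_{j+1}x}{\tau_j\tau_{j+1}x}\geq\ip{x}{\tau_{j+1}x}.
\end{equation}
\end{definition}

Remark \ref{rem:links} explains why \eqref{eq:link} is a spectral gap condition on links. Our first theorem holds for all such systems.

\begin{theorem}
\label{thm:abstract}
In a path system with $\frac12$-local spectral expansion, let
$$S_n=I+\tau_{n-1}+\tau_{n-1}\tau_{n-2}+\dots+\tau_{n-1}\cdots\tau_1 .$$
If $f$ is orthogonal to the vectors fixed by all the $\tau_j$, then
$$\nm{S_nf}^2\leq(n+1)(n-2)\nm{f}^2 .$$
\end{theorem}

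This gives the first conjecture, together with the converse of its equality statement. A poset is called connected if its Hasse diagram is connected.

\begin{theorem}
\label{thm:gap}
If $P$ is not totally ordered, then
$$\lambda_2(P)\leq\Big(1+\frac1n\Big)\Big(1-\frac2n\Big).$$
Equality holds if and only if $P$ is disconnected.
\end{theorem}

The spectral gap alone gives the mixing time $O(n^2\log n)$. For the second conjecture we prove a contraction of entropy, by a separate argument using transport on the order polytope.

\begin{theorem}
\label{thm:mixing}
For every $P$, one step of the random-to-random shuffle, or of the promotion chain, multiplies the relative entropy with respect to the uniform distribution on $L$ by at most $1-\frac1n$. From any initial state, both chains are within total variation distance $\varepsilon$ of uniform after
$$\big\lceil n\,(\log n+\log\log n+2\log(1/\varepsilon))\big\rceil$$
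steps, for every $0<\varepsilon\leq\frac12$.
\end{theorem}

The antichain shows that the order $n\log n$ is optimal for both chains. For the promotion chain it also shows that the leading constant is optimal \cite{AD}. Since a step costs $O(n)$ operations, Theorem \ref{thm:mixing} gives an almost uniform sampler with running time $O(n^2\log(n/\varepsilon))$. It also saves a factor of $n$ in the standard approximate counting algorithm; see Corollary \ref{cor:algorithms}.

\textbf{Structure of the paper.} Section 2 fixes the notation. Section 3 describes the links and checks that linear extensions have $\frac12$-local spectral expansion. Section 4 proves the descent inequality. Section 5 deduces Theorems \ref{thm:abstract} and \ref{thm:gap}. Section 6 proves Theorem \ref{thm:mixing} and its algorithmic consequences.

\section{Framework}

\subsection{Functions on linear extensions}

Let $\E$ denote the average over $L$. Equip $\mathbb{R}^L$ with the inner product $\ip fg=\E[fg]$, and set $(\tau_jf)(\pi)=f(\pi\tau_j)$. Each toggle is an involution of $L$, and toggles with $|i-j|\geq2$ act on disjoint pairs of positions. Hence $\mathbb{R}^L$ is a path system. For background on toggles and promotion see \cite{Sta2}.

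For $\sigma\in L$ and $1\leq i\leq n$, denote
$$\sigma^{(i)}=\sigma\tau_{n-1}\tau_{n-2}\cdots\tau_i .$$
Thus $\sigma^{(n)}=\sigma$ and $\sigma^{(i+1)}=\sigma^{(i)}\tau_i$. For each $i$, the map $\sigma\mapsto\sigma^{(i)}$ is a bijection of $L$.

\subsection{Shuffle operators}

In any path system, define
$$S_0=0,\qquad S_1=I,\qquad S_k=I+\tau_{k-1}S_{k-1}\quad(2\leq k\leq n).$$
For $k=n$ this is the operator of Theorem \ref{thm:abstract}.

\begin{proposition}
\label{prop:factor}
On $\mathbb{R}^L$ we have $(S_nf)(\sigma)=\sum_{i=1}^nf(\sigma^{(i)})$ and $M=\frac1{n^2}S_n^*S_n$. One step of the promotion chain takes a density $f$ to $\frac1nS_nf$.
\end{proposition}

\begin{proof}
The first formula is the definition of $S_n$. Next,
$$S_n^*S_n=\sum_{i,j}(\tau_i\cdots\tau_{n-1})(\tau_{n-1}\cdots\tau_j).$$
After cancellation, the $(i,j)$ term is the word that the shuffle applies for the pair $(i,j)$. Finally, the promotion chain with the choice $i$ moves $\pi$ to $\sigma$ exactly when $\pi=\sigma^{(i)}$.
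\end{proof}

\section{Links}

\subsection{One-dimensional links}

\begin{lemma}
\label{lem:link}
The path system $\mathbb{R}^L$ has $\frac12$-local spectral expansion. If $\tau_jx=x$ and equality holds in \eqref{eq:link}, then $\tau_{j+1}\tau_j\tau_{j+1}x=\tau_j\tau_{j+1}x$.
\end{lemma}

\begin{proof}
Write $a=\tau_j$ and $b=\tau_{j+1}$. Both sides of \eqref{eq:link} are sums over the orbits of $a,b$ on $L$, so it suffices to treat one orbit. An orbit consists of the linear extensions of the three elements in positions $j,j+1,j+2$, with all other positions fixed. There are three cases.
\begin{enumerate}
\item The three elements form an antichain, form a chain, or have exactly one comparable pair. Then $aba=bab$ on the orbit. (In the last case the orbit has three points, and $a,b$ are two different transpositions of it.) Hence $babx=abx$ and $\ip{bx}{abx}=\ip{x}{abax}=\ip{x}{bx}$.
\item One element lies below the other two, which are incomparable. Then $a=I$ on the orbit, and \eqref{eq:link} reads $\nm x^2\geq\ip x{bx}$. This holds, and equality forces $bx=x$.
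\item One element lies above the other two, which are incomparable. Then $b=I$ on the orbit, and both sides equal $\nm x^2$.
\end{enumerate}
In each case, equality implies $babx=abx$.
\end{proof}

\begin{remark}
\label{rem:links}
Let $B$ be the compression of $\tau_{j+1}$ to the fixed space of $\tau_j$. The left side of \eqref{eq:link} equals $2\nm{Bx}^2-\nm x^2$. So \eqref{eq:link} says that $(2B+I)(B-I)\succeq0$, i.e., that the spectrum of $B$ lies in $[-1,-\frac12]\cup\{1\}$.

Now identify $L$ with the top simplices of the complex of chains of proper non-empty order ideals of $P$. The orbits above are the edge sets of the links in which the ideals of sizes $j$ and $j+1$ are missing. These links are hexagons or paths with at most three edges, and $\frac12(I+B)$ is the two-step random walk on one side of them. Thus \eqref{eq:link} says that these links have spectral gap at least $\frac12$. In that form the inequality of Lemma \ref{lem:link} appears in \cite{LLO}.
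\end{remark}

\subsection{Restriction}

Fix a path system. For $0\leq k\leq n$, denote
$$H_k=\{f\in H:\tau_jf=f\text{ for all }j<k\},$$
so that $H=H_0=H_1\supseteq H_2\supseteq\dots\supseteq H_n$. Let $\Pi_k$ be the orthogonal projection on $H_k$. In $\mathbb{R}^L$ it averages over the link in which the last $n-k$ entries are fixed. For $1\leq k\leq n$, let $E_k$ be the orthogonal complement of $H_k$ in $H_{k-1}$, and let $D_k=\Pi_{k-1}-\Pi_k$ be the projection on it. Note that $E_1=0$.

Let $2\leq k\leq n$. The involution $\tau_{k-1}$ commutes with $\tau_1,\dots,\tau_{k-3}$, so it preserves $H_{k-2}$ and commutes with $\Pi_{k-2}$. It fixes $H_k$ pointwise. Hence it preserves $E_{k-1}\oplus E_k$, and the following definition makes sense.

\begin{definition}
Define $K_k:E_k\to E_k$ and $Z_k:E_k\to E_{k-1}$ by
$$\tau_{k-1}x=-K_kx+Z_kx\qquad(x\in E_k),$$
and set $N_k=(k-1)K_k-I$.
\end{definition}

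The operator $K_k$ is a self-adjoint contraction. Since $\tau_{k-1}$ is an isometry,
\begin{equation}
\label{eq:Z}
\nm{Z_kx}^2=\nm x^2-\nm{K_kx}^2 .
\end{equation}
For $k=2$ we have $\tau_1=-I$ on $E_2$, so $K_2=I$, $Z_2=0$ and $N_2=0$.

\subsection{Connectivity}

\begin{proposition}
\label{prop:positive}
In every path system, $I+K_k$ is positive definite on $E_k$.
\end{proposition}

\begin{proof}
Suppose that $K_kx=-x$. Then $Z_kx=0$ by \eqref{eq:Z}, so $\tau_{k-1}x=x$. As $x\in H_{k-1}$, this gives $x\in H_k\cap E_k=0$.
\end{proof}

We also recall two standard facts about posets.

\begin{proposition}
\label{prop:connected}
Any two linear extensions are joined by a sequence of toggles, so in $\mathbb{R}^L$ the space $H_n$ consists of the constants. If $v$ covers $u$, then $v$ immediately follows $u$ in some linear extension.
\end{proposition}

\begin{proof}
If $\pi\neq\sigma$, then some consecutive pair of $\pi$ appears in the opposite order in $\sigma$. This pair is incomparable, and toggling it reduces the number of pairs on which $\pi$ and $\sigma$ disagree. For the second claim, list the order ideal $\{w:w\prec v,\ w\neq u\}$, then $u$, then $v$, and then the remaining elements.
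\end{proof}

\section{Spectral gaps of links}

In this section $H$ is a path system with $\frac12$-local spectral expansion. The next lemma is our form of the descent step of \cite{Opp}. It compares two consecutive levels as quadratic forms, and we will need this comparison as well as the bound on eigenvalues that it implies.

\begin{lemma}
\label{lem:descent}
For $3\leq k\leq n$ and $x\in E_k$,
\begin{equation}
\label{eq:descent}
\ip{Z_kx}{N_{k-1}Z_kx}\leq\ip{x}{(I+K_k)N_kx}.
\end{equation}
Equality holds if and only if it holds in \eqref{eq:link} for this $x$ and $j=k-2$.
\end{lemma}

\begin{proof}
Write $K=K_k$ and $Z=Z_k$. The involution $\tau_{k-2}$ fixes $E_k$ pointwise, and it maps $E_{k-1}$ into $E_{k-2}\oplus E_{k-1}$, which is orthogonal to $E_k$. Since $\tau_{k-1}x=-Kx+Zx$, we get
$$\ip{\tau_{k-1}x}{\tau_{k-2}\tau_{k-1}x}=\nm{Kx}^2-\ip{Zx}{K_{k-1}Zx},\qquad \ip x{\tau_{k-1}x}=-\ip x{Kx}.$$
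So \eqref{eq:link} for $x$ is the inequality
$$\ip{Zx}{K_{k-1}Zx}\leq\ip x{(I+K)Kx}.$$
Multiply it by $k-2$, and subtract the identity $\nm{Zx}^2=\ip x{(I+K)(I-K)x}$. As $(k-2)K-(I-K)=N_k$, the result is \eqref{eq:descent}.
\end{proof}

\begin{corollary}
\label{cor:descent}
For $2\leq k\leq n$ we have $N_k\succeq0$, that is, $K_k\succeq\frac1{k-1}I$.
\end{corollary}

\begin{proof}
We have $N_2=0$. If $N_{k-1}\succeq0$, then $(I+K_k)N_k\succeq0$ by Lemma \ref{lem:descent}. The two factors commute, and the first is positive definite by Proposition \ref{prop:positive}. Hence $N_k\succeq0$.
\end{proof}

\begin{remark}
The operator $I+K_k$ is the compression of $I-\tau_{k-1}$ to $E_k$, and it plays the role of the Laplacian of a link. The corollary bounds its gap by $\frac k{k-1}$. The sequence $2,\frac32,\frac43,\dots$ is the orbit of $2$ under the map $\lambda\mapsto2-\frac1\lambda$ of \cite{Opp}.
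\end{remark}

\section{Spectral gap of the shuffle}

\subsection{The upper bound}

Let $H$ be as in Section 4, and fix $f\in H$ with $\Pi_nf=0$. For $1\leq k\leq n$, denote
$$x_k=D_kf,\qquad y_k=D_kS_kf,\qquad r_k=(k+1)f-S_kf .$$
Then $x_1=y_1=0$, and $f=x_2+\dots+x_n$ is an orthogonal decomposition. We begin with an identity that uses no expansion.

\begin{lemma}
\label{lem:identity}
We have
\begin{align*}
(n-2)\nm f^2-\frac{\nm{S_nf}^2}{n+1}
={}&\sum_{k=2}^n\Big(\frac{\nm{y_k}^2}{k(k+1)}-\frac2k\ip{x_k}{y_k}\Big)\\
&+\sum_{k=2}^n\frac{\nm{(I-\Pi_{k-1})r_k}^2}{k(k+1)} .
\end{align*}
\end{lemma}

\begin{proof}
Expanding the squares shows that for every $s\in H$,
$$\frac{\nm{f+s}^2}{k+1}-\frac{\nm s^2}{k}=\nm f^2-\frac{\nm{kf-s}^2}{k(k+1)} .$$
Apply this with $s=\tau_{k-1}S_{k-1}f$, and with $s=0$ when $k=1$. Then $f+s=S_kf$, $\nm s=\nm{S_{k-1}f}$ and $kf-s=r_k$. Summing over $k$ gives
\begin{equation}
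\label{eq:telescope}
\frac{\nm{S_nf}^2}{n+1}=n\nm f^2-\sum_{k=1}^n\frac{\nm{r_k}^2}{k(k+1)} .
\end{equation}

For $j<k$ we have $\Pi_k\tau_j=\Pi_k$. Hence $\Pi_kS_k=k\Pi_k$ and $\Pi_kr_k=\Pi_kf$. Also $D_kr_k=(k+1)x_k-y_k$. Therefore
$$\nm{r_k}^2=\sum_{j>k}\nm{x_j}^2+\nm{(k+1)x_k-y_k}^2+\nm{(I-\Pi_{k-1})r_k}^2 .$$
Substitute this in the sum in \eqref{eq:telescope}. The total coefficient of $\nm{x_j}^2$ in that sum is
$$\sum_{k=1}^{j-1}\frac1{k(k+1)}+\frac{j+1}j=2 .$$
These terms add up to $2\nm f^2$, and the remaining terms are the ones in the statement.
\end{proof}

It remains to control the terms $\ip{x_k}{y_k}$, which can have either sign. The vectors $y_k$ satisfy a recursion in terms of the operators of Section 3.

\begin{lemma}
\label{lem:recursion}
For $2\leq k\leq n$,
\begin{align}
y_k&=-N_kx_k+Z_k^*y_{k-1},\label{eq:y}\\
D_{k-1}r_k&=kx_{k-1}-(k-1)Z_kx_k-D_{k-1}\tau_{k-1}y_{k-1}.\label{eq:r}
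\end{align}
\end{lemma}

\begin{proof}
We have $\Pi_{k-2}S_{k-1}f=(k-1)\Pi_{k-1}f+y_{k-1}$ and $\Pi_{k-1}f=\Pi_kf+x_k$. Since $\tau_{k-1}$ commutes with $\Pi_{k-2}$ and fixes $\Pi_kf$,
$$\Pi_{k-2}S_kf=\Pi_{k-2}f+(k-1)\Pi_kf+(k-1)\tau_{k-1}x_k+\tau_{k-1}y_{k-1}.$$
Self-adjointness of $\tau_{k-1}$ gives $D_k\tau_{k-1}y_{k-1}=Z_k^*y_{k-1}$. Applying $D_k$ now gives \eqref{eq:y}, and applying $D_{k-1}$ gives \eqref{eq:r}.
\end{proof}

\begin{proposition}
\label{prop:main}
We have
$$\sum_{k=2}^n\Big(\frac{\nm{y_k}^2}{k(k+1)}-\frac2k\ip{x_k}{y_k}\Big)\geq\sum_{k=2}^n\frac1k\ip{x_k}{N_kx_k}.$$
\end{proposition}

\begin{proof}
Denote
$$\Gamma_k=\sum_{j=2}^k\Big(\frac{\nm{y_j}^2}{j(j+1)}-\frac2j\ip{x_j}{y_j}-\frac1j\ip{x_j}{N_jx_j}\Big).$$
We show by induction on $k\geq2$ that for every $p\in E_k$,
\begin{equation}
\label{eq:induction}
\Gamma_k\geq\frac{\nm{y_k}^2}{k(k+1)}+\frac{2\ip{y_k}p-\ip p{N_kp}}k .
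\end{equation}
Taking $k=n$ and $p=0$ then proves the proposition. For $k=2$ both sides vanish, because $N_2=0$ and $y_2=0$.

Let $k\geq3$, and write $K,N,Z$ for $K_k,N_k,Z_k$. Given $p\in E_k$, put $q=p+x_k$. By the definition of $\Gamma_k$, inequality \eqref{eq:induction} is equivalent to
$$k\Gamma_{k-1}\geq2\ip{y_k}q+\ip{x_k}{Nx_k}-\ip p{Np}.$$
After substituting \eqref{eq:y} and $p=q-x_k$, this becomes
\begin{equation}
\label{eq:goal}
k\Gamma_{k-1}\geq2\ip{y_{k-1}}{Zq}-\ip q{Nq}.
\end{equation}

Let $g=(I+K)^{-1}q$. Since $N+kI=(k-1)(I+K)$, we have
\begin{equation}
\label{eq:g}
(N+kI)g=(k-1)q .
\end{equation}
Apply the induction hypothesis with the vector $Zg\in E_{k-1}$, and use the inequality $\nm{y_{k-1}}^2\geq2\ip{y_{k-1}}{ZNg}-\nm{ZNg}^2$. Together with \eqref{eq:g}, this gives
\begin{align*}
k(k-1)\Gamma_{k-1}&\geq\nm{y_{k-1}}^2+2k\ip{y_{k-1}}{Zg}-k\ip{Zg}{N_{k-1}Zg}\\
&\geq2(k-1)\ip{y_{k-1}}{Zq}-\nm{ZNg}^2-k\ip{Zg}{N_{k-1}Zg}.
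\end{align*}
The operator $Z$ is a contraction, and $K\succeq0$ by Corollary \ref{cor:descent}. Hence
$$\nm{ZNg}^2\leq\nm{Ng}^2\leq\ip g{(I+K)N^2g}.$$
By Lemma \ref{lem:descent}, $\ip{Zg}{N_{k-1}Zg}\leq\ip g{(I+K)Ng}$. Using \eqref{eq:g} again,
$$\nm{ZNg}^2+k\ip{Zg}{N_{k-1}Zg}\leq\ip g{(I+K)N(N+kI)g}=(k-1)\ip q{Nq}.$$
Dividing by $k-1$ gives \eqref{eq:goal}.
\end{proof}

Lemma \ref{lem:identity}, Proposition \ref{prop:main} and Corollary \ref{cor:descent} give the following statement, which contains Theorem \ref{thm:abstract}.

\begin{corollary}
\label{cor:slack}
If $\Pi_nf=0$, then
$$(n-2)\nm f^2-\frac{\nm{S_nf}^2}{n+1}\geq\sum_{k=2}^n\frac{\ip{x_k}{N_kx_k}}k+\sum_{k=2}^n\frac{\nm{(I-\Pi_{k-1})r_k}^2}{k(k+1)}\geq0 .$$
\end{corollary}

By Lemma \ref{lem:link} and Propositions \ref{prop:factor} and \ref{prop:connected}, we obtain $\lambda_2(P)\leq(n+1)(n-2)/n^2$. This is the inequality in Theorem \ref{thm:gap}.

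\subsection{The case of equality}

The next two propositions complete the proof of Theorem \ref{thm:gap}. The first is the easy direction, and we include it for completeness (cf.\ \cite{AST}). Below, $s_j$ is the transposition of $j$ and $j+1$.

\begin{proposition}
If $P$ is disconnected, then $\lambda_2(P)=(n+1)(n-2)/n^2$.
\end{proposition}

\begin{proof}
Let $Q$ be a connected component of $P$, and let $\chi_i$ be the indicator of the event $\pi_i\in Q$. Two comparable elements are either both in $Q$ or both outside it, so $\tau_j\chi_i=\chi_{s_j(i)}$. It follows that $\E\chi_i$ does not depend on $i$, and that $\ip{\chi_i}{\chi_l}$ depends only on whether $i=l$. The $\chi_i$ are not all equal. So there is $\kappa>0$ such that whenever $\sum a_i=0$, the function $\sum a_i\chi_i$ has mean zero and squared norm $\kappa\sum a_i^2$.

Take $f=\sum_{l=1}^n(l-\frac{n+1}2)\chi_l$. The word $\tau_{n-1}\cdots\tau_i$ fixes $\chi_l$ for $l<i$, sends $\chi_i$ to $\chi_n$, and sends $\chi_l$ to $\chi_{l-1}$ for $l>i$. Summing over $i$,
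$$S_nf=(n+1)\sum_{l=1}^{n-1}\Big(l-\frac n2\Big)\chi_l .$$
Therefore
\[
\frac{\nm{S_nf}^2}{\nm f^2}=(n+1)^2\,\frac{(n-2)(n-1)n}{(n-1)n(n+1)}=(n+1)(n-2).\qedhere
\]
\end{proof}

\begin{proposition}
If $\lambda_2(P)=(n+1)(n-2)/n^2$, then $P$ is disconnected.
\end{proposition}

\begin{proof}
Let $f\neq0$ be a corresponding eigenfunction with mean zero. By Corollary \ref{cor:slack}, $N_kx_k=0$ and $r_k\in H_{k-1}$ for every $k$. Then \eqref{eq:y} gives $y_k=0$ for every $k$, and \eqref{eq:r} gives
\begin{equation}
\label{eq:equality}
kx_{k-1}=(k-1)Z_kx_k=(k-1)\tau_{k-1}x_k+x_k\qquad(3\leq k\leq n).
\end{equation}
In particular $x_n\neq0$. Moreover, both sides of \eqref{eq:descent} vanish at $x=x_k$. By Lemmas \ref{lem:descent} and \ref{lem:link},
\begin{equation}
\label{eq:braid}
\tau_{k-1}\tau_{k-2}\tau_{k-1}x_k=\tau_{k-2}\tau_{k-1}x_k\qquad(3\leq k\leq n).
\end{equation}

Define $\varphi_n=x_n$ and $\varphi_i=\tau_i\varphi_{i+1}$ for $i<n$. We claim that
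\begin{equation}
\label{eq:permute}
\tau_j\varphi_i=\varphi_{s_j(i)}\quad\text{for all }i,j .
\end{equation}
For $j\in\{i-1,i\}$ this is the definition. For $j\leq i-2$ it holds because $\tau_j$ fixes $x_n$ and commutes with $\tau_i,\dots,\tau_{n-1}$.

Using these cases and \eqref{eq:equality}, downward induction on $k$ shows that $x_k$ is a non-zero multiple of $\varphi_k$ plus a combination of $\varphi_{k+1},\dots,\varphi_n$. The latter functions are fixed by $\tau_{k-2}$ and $\tau_{k-1}$, so \eqref{eq:braid} also holds with $\varphi_k$ in place of $x_k$. That is, $\tau_{k-1}\varphi_{k-2}=\varphi_{k-2}$, which is the case $j=i+1$. Finally, if $j\geq i+2$, then $\varphi_i=\tau_i\cdots\tau_{j-2}\varphi_{j-1}$. The toggle $\tau_j$ commutes with this word and fixes $\varphi_{j-1}$. This proves \eqref{eq:permute}.

For $\pi\in L$, define $c_\pi:P\to\mathbb{R}$ by $c_\pi(\pi_i)=\varphi_i(\pi)$. By \eqref{eq:permute}, $c_\pi$ is unchanged when a toggle is applied to $\pi$. So by Proposition \ref{prop:connected}, $c=c_\pi$ does not depend on $\pi$. If $v$ covers $u$, choose $\pi$ and $j$ with $\pi_j=u$ and $\pi_{j+1}=v$. Then $\pi\tau_j=\pi$, and
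$$c(u)=\varphi_j(\pi)=\varphi_{j+1}(\pi\tau_j)=c(v).$$
Thus $c$ is constant on the components of $P$. But $x_n(\pi)=c(\pi_n)$ is a non-zero function with mean zero, so $c$ is not constant.
\end{proof}

\section{Mixing time of the shuffle}

For $f\geq0$ on $L$ with $\E f=1$, denote $\Ent f=\E[f\log f]$. We will bound $\Ent f$ by the entropies of the restrictions of $f$ to the paths $\sigma^{(1)},\dots,\sigma^{(n)}$.

The tool is Knothe's triangular transport map \cite{Kno}, applied on the order polytope \cite{Sta1}. Triangular maps were used by Ascolani, Lavenant and Zanella \cite{ALZ} to prove entropy contraction for Gibbs samplers, which move along coordinate lines. Our paths correspond to broken lines that reflect at the boundary of the polytope. The point of the next proof is that the map stays monotone through each reflection.

\begin{lemma}
\label{lem:transport}
Let $f>0$ on $L$ with $\E f=1$. There is $W:L\times\{1,\dots,n\}\to(0,\infty)$ such that for all $\sigma,\pi\in L$,
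$$\frac1n\sum_{i=1}^nW(\sigma^{(i)},i)\leq1\qquad\text{and}\qquad\prod_{i=1}^nW(\pi,i)\geq f(\pi).$$
\end{lemma}

\begin{proof}
Name the elements of $P$ by $1,\dots,n$ so that $u\prec v$ implies $u<v$. Let
$$O=\{z\in(0,1)^n:z_u<z_v\text{ whenever }u\prec v\}.$$
For $z\in O$, let $\pi(z)\in L$ list the elements by increasing coordinate, with ties broken by name. Up to a null set, $O$ is the disjoint union of the simplices
$$C_\pi=\{0<z_{\pi_1}<\dots<z_{\pi_n}<1\},\qquad\pi\in L,$$
each of volume $1/n!$. Let $\mu$ be the uniform probability density on $O$, and let $\rho(z)=f(\pi(z))\mu(z)$, which is also a probability density.

\emph{The map.} Under either density, given $z_1,\dots,z_{v-1}$, the coordinate $z_v$ ranges over the interval $(m_v(z),1)$. Here $m_v(z)=\max_{u\prec v}z_u$, with $\max\emptyset=0$. Denote the conditional densities by $\rho_v(\,\cdot\mid z_{<v})$ and $\mu_v(\,\cdot\mid z_{<v})$. They are positive and piecewise polynomial on this interval. Define $T=(T_1,\dots,T_n)$ recursively by requiring $T_v\in(m_v(T),1)$ and
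$$\int_{m_v(T)}^{T_v}\mu_v(s\mid T_{<v})\,ds=\int_{m_v(z)}^{z_v}\rho_v(s\mid z_{<v})\,ds .$$
This map has the following properties.
\begin{enumerate}
\item[(a)] $T(O)\subseteq O$.
\item[(b)] $T_v$ depends only on $z_1,\dots,z_v$, and is increasing in $z_v$.
\item[(c)] For fixed $z_{<v}$ and all but finitely many $z_v$, the derivative $\partial T_v/\partial z_v$ equals
$$J_v(z)=\frac{\rho_v(z_v\mid z_{<v})}{\mu_v(T_v\mid T_{<v})}>0 .$$
\item[(d)] $\prod_vJ_v(z)=\rho(z)/\mu(T(z))=f(\pi(z))$.
\end{enumerate}
Define $W(\pi,i)$ to be the average of $J_{\pi_i}$ over $C_\pi$.

\emph{The first inequality.} Fix $\sigma\in L$ and $0=t_0<t_1<\dots<t_{n-1}<t_n=1$. For $s\in(t_{i-1},t_i)$, let $z(s)$ be the point of $C_{\sigma^{(i)}}$ whose coordinates, in increasing order, are
$$t_1,\dots,t_{i-1},s,t_i,\dots,t_{n-1}.$$
The element with coordinate $s$ is $u_i=\sigma^{(i)}_i$. Set $U(s)=T_{u_i}(z(s))$. We claim that $U$ is increasing.

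On each interval $(t_{i-1},t_i)$ this is (b). Now let $t_{i-1}<s<t_i<s'<t_{i+1}$, and put $u=u_i$ and $v=\sigma^{(i)}_{i+1}$.
\begin{itemize}
\item If $u,v$ are incomparable, then $\tau_i$ swaps them. So $u_{i+1}=u$, and $z(s),z(s')$ differ only in the coordinate $u$. By (b), $U(s)<U(s')$.
\item If $u\prec v$, then $\sigma^{(i+1)}=\sigma^{(i)}$ and $u_{i+1}=v$. The pair $(z_u,z_v)$ changes from $(s,t_i)$ to $(t_i,s')$, and no other coordinate changes. Since $u<v$, properties (b) and (a) give
$$U(s)=T_u(z(s))<T_u(z(s'))<T_v(z(s'))=U(s').$$
\end{itemize}
This proves the claim. Since $U$ takes values in $(0,1)$,
$$\sum_{i=1}^n\int_{t_{i-1}}^{t_i}J_{u_i}(z(s))\,ds=\int_0^1U'(s)\,ds\leq1 .$$
Integrate this over $(t_1,\dots,t_{n-1})$, which ranges over a simplex of volume $1/(n-1)!$. In the $i$-th term, the map $(t,s)\mapsto z(s)$ is a permutation of coordinates onto $C_{\sigma^{(i)}}$. We obtain
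$$\frac1{n!}\sum_{i=1}^nW(\sigma^{(i)},i)\leq\frac1{(n-1)!},$$
as required. In particular $W$ is finite.

\emph{The second inequality.} By (d) and the inequality of arithmetic and geometric means, every $z\in C_\pi$ satisfies
$$\Big(\frac{f(\pi)}{\prod_iW(\pi,i)}\Big)^{1/n}\leq\frac1n\sum_{i=1}^n\frac{J_{\pi_i}(z)}{W(\pi,i)} .$$
The right side has average $1$ over $C_\pi$.
\end{proof}

\begin{proposition}
\label{prop:entropy}
If $f\geq0$ and $\E f=1$, then $\Ent(\frac1nS_nf)\leq(1-\frac1n)\Ent f$.
\end{proposition}

\begin{proof}
By continuity we may assume that $f>0$. Let $W$ be as in Lemma \ref{lem:transport}. Define functions of $\sigma\in L$ by
$$f_i=f(\sigma^{(i)}),\qquad W_i=W(\sigma^{(i)},i),\qquad\bar f=\frac1n\sum_if_i=\frac1nS_nf .$$
Since $\log a\leq a-1$,
$$\sum_if_i\log\frac{W_i\bar f}{f_i}\leq\bar f\sum_iW_i-n\bar f\leq0 .$$
Each map $\sigma\mapsto\sigma^{(i)}$ is a bijection, so
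\begin{align*}
\Ent f&\leq\sum_i\E[f\log W(\cdot,i)]=\E\sum_if_i\log W_i\\
&\leq\E\sum_if_i\log\frac{f_i}{\bar f}=n\,(\Ent f-\Ent\bar f).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mixing}]
For the promotion chain, the contraction follows from Propositions \ref{prop:factor} and \ref{prop:entropy}. For the shuffle, write $Mf=\frac1nS_n^*(\frac1nS_nf)$. The operator $\frac1nS_n^*$ is an average of permutations of $L$, so by convexity it does not increase the entropy.

A point mass has entropy $\log|L|\leq n\log n$. After $t$ steps the entropy is therefore at most $e^{-t/n}\,n\log n$. For the stated number of steps this is at most $\varepsilon^2$, and Pinsker's inequality completes the proof.
\end{proof}

For the algorithms, $P$ is given by the adjacency matrix of any directed acyclic graph whose transitive closure is $P$. A matrix lookup, an arithmetic operation on indices, and the choice of a random index each have unit cost. Part 2 below uses the standard reduction of counting to sampling by way of sorting \cite{BW,BD}.

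\begin{corollary}
\label{cor:algorithms}
Let $0<\varepsilon\leq\frac12$.
\begin{enumerate}
\item A linear extension whose law is within total variation distance $\varepsilon$ of uniform can be generated in time $O(n^2\log(n/\varepsilon))$.
\item With probability at least $\frac34$, the number $|L|$ can be approximated within a factor $1\pm\varepsilon$ in time $O(\varepsilon^{-2}n^4\log^2n\,\log(n/\varepsilon))$.
\end{enumerate}
\end{corollary}

\begin{proof}
A topological sort gives an initial state in time $O(n^2)$. Two consecutive elements of a linear extension are comparable exactly when they are joined by an edge of the input graph. So a toggle costs $O(1)$ and a step of either chain costs $O(n)$. Part 1 now follows from Theorem \ref{thm:mixing}.

For part 2, suppose first that exact samples are available. Run merge sort on the elements of $P$, which makes at most $m=n\lceil\log_2n\rceil$ comparisons. Answer each comparison by the majority among $O(\log n)$ fresh samples from the current poset, and add the answer to the graph as an edge. Let $p_j$ be the fraction of linear extensions that survive the $j$-th answer. The final poset is a total order, so $|L|^{-1}=\prod_jp_j$. By Hoeffding's inequality, with probability at least $0.95$ all the $p_j$ are at least $\frac13$.

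Estimate each $p_j$ from $R=\lceil Cm/\varepsilon^2\rceil$ fresh samples. The product of the estimates is unbiased, and its relative variance is at most $(1+2/R)^m-1$. If the constant $C$ is large, Chebyshev's inequality shows that the reciprocal of the product is within a factor $1\pm\varepsilon$ of $|L|$ with probability at least $0.95$.

In total $O(m^2/\varepsilon^2)$ samples are used. Generate each of them by part 1, with error a small constant times $\varepsilon^2/m^2$. This changes the success probability by at most $0.05$ and gives the stated running time.
\end{proof}

\end{document}
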